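\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\op}[1]{\textsc{#1}}
\newcommand{\PP}{\mathcal{P}}
\title{Optimal Dynamic Connectivity in External Memory\\
and Applications to Minimum Spanning Forests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a deterministic structure for fully dynamic connectivity in the external memory model with block size $B$. On a general undirected graph with $n$ vertices and $m$ edges, it performs \op{Insert} and \op{Delete} in $O(\log_B n)$ amortized I/Os and answers \op{Connected} in $O(\log_B n)$ worst-case I/Os, in linear space. We assume that $B\ge\log^c n$ for a constant $c$. The bounds match the $\Omega(\log_B n)$ lower bound [P\u{a}tra\c{s}cu and Demaine, SICOMP 2006], and so settle the complexity of the problem for all such block sizes. The best earlier update bounds that we know of come from internal memory: $O(\log^2 n/\log\log n)$ deterministically [Wulff-Nilsen, SODA 2013] and $O(\log n(\log\log n)^2)$ in expectation [Huang et al., TheoretiCS 2023].

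Under the same assumption, we maintain a minimum spanning forest deterministically in $O(\log_B^2 n)$ amortized I/Os per insertion or deletion, again in linear space. This compares to $O(\log^4 n/\log\log n)$ [Holm et al., ESA 2015].
\end{abstract}

\section{Introduction}

Connectivity is the most basic problem on dynamic graphs, and many other dynamic algorithms depend on it. The task is to store an undirected graph $G$ on $n$ vertices under an online sequence of these operations:
\begin{itemize}
\item \op{Insert}(edge $e$): Add $e$ to $G$.
\item \op{Delete}(edge $e$): Remove $e$ from $G$.
\item \op{Connected}(vertices $u,v$): Report whether $G$ has a path from $u$ to $v$.
\end{itemize}
In the \emph{minimum spanning forest (MSF)} problem the edges have weights, and every update must report how the MSF changes.

We work in the \emph{external memory model} \cite{AV88}. The disk consists of blocks of $B$ words, each of $\Theta(\log n)$ bits. The cost of an algorithm is the number of blocks it moves between the disk and a main memory of $M$ words. Our structures need only $M=\Theta(B)$. A weight occupies one word and is only copied and compared.

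\begin{table}[h]
\centering
\begin{tabular}{lll}
 & Update & \op{Connected}\\
\cite{HLT01} & $\log^2 n$ & $\log n/\log\log n$\\
\cite{W13} & $\log^2 n/\log\log n$ & $\log n/\log\log n$\\
\cite{HHKPT23}$^*$ & $\log n(\log\log n)^2$ & $\log n/\log\log\log n$\\
New & $\log_B n$ & $\log_B n$\\\hline
\cite{HLT01} & $\log^4 n$ & \\
\cite{HRW15}$^*$ & $\log^4 n/\log\log n$ & \\
New & $\log_B^2 n$ &
\end{tabular}
\caption{Asymptotic costs for connectivity (upper part) and MSF (lower part) in general graphs. Update costs are amortized. The new bounds assume $B\ge\log^c n$. $^*$Randomized.}\label{tab}
\end{table}

\subsection{Previous work}

P\u{a}tra\c{s}cu and Demaine \cite{PD06} proved that dynamic connectivity needs $\Omega(\log n)$ time per operation in internal memory, and $\Omega(\log_B n)$ I/Os per operation in external memory with $M=O(B)$. Their bounds allow amortization and randomization, and they hold already for forests. Whether general graphs are harder than these bounds suggest is a long-standing question.

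In internal memory, Henzinger and King \cite{HK99} obtained the first polylogarithmic bounds, and Holm, de Lichtenberg and Thorup \cite{HLT01} the first deterministic ones. Table~\ref{tab} lists the later improvements. For recent polylogarithmic worst-case bounds, see Meierhans, Probst Gutenberg and Yeh \cite{MPY26}.

In external memory, there are structures for dynamic forests \cite{CGR95} and for union-find sequences given in advance \cite{AAY10}. Graph sketches can absorb a stream of updates with few I/Os, but extracting the components then requires sorting the sketches of all vertices \cite{BFJKTW25}. We know of no earlier result that gives $o(\log n)$ I/Os per operation on general graphs.

\subsection{Our contributions}

We show that for $B\ge\log^c n$, general graphs are no harder than forests: $O(\log_B n)$ I/Os per operation suffice, deterministically (Theorem~\ref{thm:conn}). Equivalently, the cell-probe complexity of dynamic connectivity is $\Theta(\log n/\log w)$ for cells of $w\ge\log^{c+1}n$ bits. For MSF we obtain $O(\log_B^2 n)$ I/Os per update (Theorem~\ref{thm:msf}). Both bounds are constant when $B=n^{\Omega(1)}$.

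The results have limits. The constant $c$ is large, and we have not tried to reduce it. Smaller blocks remain open, including the internal memory case $B=O(1)$; there \cite{HHKPT23} is within a factor $O((\log\log n)^3)$ of the lower bound. Our structures need to know $B$, and we do not claim that the MSF bound is tight.

\subsection{Our approach}

Our starting point is the $x$-treap, the priority queue of Iacono, Jacob and Tsakalidis \cite{IJT19}, which builds on \cite{BFMZ04,CR18}. It orders its elements in two independent ways. Keys decide which substructure an element belongs to, and priorities decide which elements sit in the \emph{front buffer} above that substructure. A change is recorded at the top, while outdated copies stay below, at most one per level. Scans are cheap enough to absorb a factor polynomial in a parameter $\lambda$, and this buys a logarithm with a large base. We carry this design over to graphs. We use none of the theorems of \cite{IJT19}.

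In the algorithm of \cite{HLT01}, deleting an edge of the spanning forest starts a search through the non-tree edges that touch a subtree $T$. An edge that does not leave $T$ is promoted to a higher level, which can happen $\log n$ times to each edge. Every test and every promotion visits the far endpoint of an edge, which is a random access. We can afford to locate only $O(1)$ vertices per update.

We therefore cut each non-tree edge into two \emph{stubs}, one at each endpoint, and regard the stubs in $T$ as a priority queue ordered by edge. The two stubs of an edge inside $T$ leave the queue consecutively. The first stub that leaves without its twin belongs to a replacement edge. So the search never looks up a far endpoint. This is a deterministic counterpart of the cancellation used in graph sketches \cite{KKM13}.

In place of key ranges we use clusters with two boundary vertices, as in top trees \cite{AHLT05}. A single hierarchy of clusters serves all levels, as in the 2-edge-connectivity structure of \cite{HLT01}. Although $T$ is not known in advance, the stubs of a cluster fall into $O(\log^2 n)$ classes that no later $T$ can split. Each class gets its own front buffers. Searches and promotions then take place in main memory, and they stall only when some front buffer has been used up. Layers of the hierarchy are rebuilt periodically, in the manner of \cite{BS80}, which keeps its depth at $O(\log_\lambda n)$.

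\section{The $\lambda$-forest}

A \emph{$\lambda$-forest} stores a loopless graph $G$ on a subset of $\{1,\dots,n\}$, with at most $n^2$ edges, together with a spanning forest $F$. Edges have $O(\log n)$-bit names. They are totally ordered by weight, with ties broken by name. The \emph{size} of $G$ is its number of vertices plus edges. The \emph{interface operations} are \op{Insert}, \op{Delete} and \op{Connected}, and \op{Delete} reports the edge, if any, that enters $F$.

Let $\ell=\lfloor\log_2 n\rfloor+1$. We assume that $n$ exceeds a suitable constant and that $B\le n^3$, since otherwise $G$ fits in $O(1)$ blocks.

\begin{theorem}\label{thm:forest}
There is a constant $d$ such that the following holds for every power of four $\lambda$ with $\ell^{12}\le\lambda\le B^{1/d}$. Building a $\lambda$-forest on a graph of size $s$ with a given spanning forest, and then performing $t$ updates, takes
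\[O\left((t+1)\log_\lambda n+s/\lambda^{1/4}\right)\]
I/Os. A query takes $O(\log_\lambda n)$ I/Os. When the graph has size $s'$, the space is $O(1+s'/B)$ blocks. If $F$ is initially the MSF and there are no insertions, then $F$ remains the MSF.
\end{theorem}

The proof occupies the rest of this section.

\paragraph{Levels.}
Every edge has a \emph{level}, initially $1$. An inserted edge joins $F$ exactly if it connects two trees. Let $F_i$ consist of the tree edges of level at least $i$. To \emph{promote} an edge is to add one to its level. Our structure carries out the following known procedure.

\begin{lemma}[{\cite[Sections 3 and 4]{HLT01}}]\label{lem:hlt}
Suppose that after each removal of a tree edge $uv$, of level $i_0$, we do the following for $i=i_0,i_0-1,\dots,1$.
\begin{itemize}
\item[(a)] Among the components of $u$ and $v$ in $F_i$, let $T$ be one with the fewest vertices. Promote its tree edges of level $i$.
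\item[(b)] Go through the non-tree edges of level $i$ that touch $T$, in increasing order. Promote each one that has both endpoints in $T$. On meeting one that does not, add it to $F$ and end the whole procedure.
\end{itemize}
Then $F$ remains a spanning forest and no level exceeds $\ell$. If $F$ is initially the MSF and there are no insertions, it remains the MSF.
\end{lemma}

\paragraph{Atoms and clusters.}
We represent $G$ by three kinds of \emph{atoms}. Every vertex has a \emph{marker}, which touches that vertex. Every tree edge is an atom that touches its two endpoints. Every non-tree edge has two twin \emph{stubs}, one touching each endpoint. A stub has the level of its edge. Stubs are ordered by edge and then by endpoint, so twins are consecutive.

A \emph{cluster} is a set $C$ of atoms with a \emph{boundary} $\partial C$ of at most two vertices touched by $C$, such that:
\begin{itemize}
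\item every vertex touched both by $C$ and by an atom outside $C$ is in $\partial C$;
\item if $|\partial C|=2$, the two boundary vertices are joined by a path of tree edges in $C$, called the \emph{spine}.
\end{itemize}
A single atom is a cluster, with the vertices it touches as its boundary. The \emph{skeleton} of a family of disjoint clusters is the graph on their boundary vertices with one edge per spine. That edge has the \emph{spine level}, which is the least level on the spine.

For a set $X$ of atoms, let $\beta_X(u,v)$ be the least level on the path from $u$ to $v$ formed by tree edges of $X$. It is $\infty$ if $u=v$, and $0$ if there is no such path. We define $\beta_H$ for a skeleton $H$ in the same way.

\begin{lemma}\label{lem:comp}
Let $\PP$ be a family of disjoint clusters with union $U$ and skeleton $H$. Then $H$ is a forest. If $u$ is a vertex of $H$ and $v$ is touched by $C\in\PP$, then
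\[\beta_U(u,v)=\max_{a\in\partial C}\min\{\beta_H(u,a),\beta_C(a,v)\},\]
where an empty maximum is $0$.
\end{lemma}
\begin{proof}
The spines are edge-disjoint paths of $F$, so a cycle of $H$ would give a closed trail in $F$. Each positive term on the right describes a walk from $u$ to $v$, and in a forest this walk contains the path. This proves ``$\ge$''.

Conversely, cut the path from $u$ to $v$ into maximal segments that lie in one member of $\PP$. Every end of a segment, except possibly $v$, is in the boundary of that member. If $v\in\partial C$, all segments are spines and we take $a=v$. Otherwise the last segment lies in $C$ and starts at some $a\in\partial C$, and the earlier segments are spines.
\end{proof}

\paragraph{Records.}
The \emph{type} in $C$ of a marker or stub at vertex $v$ is the vector $(\beta_C(a,v))_{a\in\partial C}$. When $C$ is created, its markers and stubs are divided by type into at most $(\ell+2)^2$ \emph{classes}. Let $K=\sqrt\lambda$. The \emph{record} of $C$ consists of:
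\begin{itemize}
\item its name, its boundary and its current spine level;
\item for every class, its current type and its number of markers;
\item for every class and every $j\le\ell$, a \emph{front buffer} of at most $K$ stubs of that class that had level $j$ when $C$ was created, each stored with its current level and a \emph{guard bit};
\item a \emph{rear buffer} that logs changes to the levels of tree edges (Section~\ref{sec:raise}).
\end{itemize}
A stub in a front buffer is \emph{listed} in $C$. If its bit is set, it is a \emph{guard} of $C$. The atoms, boundary, classes, listed stubs and guards of $C$ never change. We will see that a rear buffer has at most $2\ell^2$ entries, so a record takes $O(K\ell^3)=O(\lambda)$ words. The record of an atom takes $O(1)$ words and has no rear buffer. A stub lists itself and is not its own guard.

\paragraph{Layers.}
The structure has \emph{layers} $1,\dots,h$. A cluster created in layer $r$ has \emph{rank} $r$, and atoms have rank $h+1$. A cluster of rank $r\le h$ is the disjoint union of at most
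\[\Lambda=3^{\lceil40\ln(2\lambda)\rceil}=\lambda^{O(1)}\]
\emph{children} of larger rank. Its \emph{page} stores its boundary and the records of its children contiguously. Its name is its rank together with the address of its page. It is \emph{live} until it is opened (Section~\ref{sec:expose}). A \emph{piece} is an atom or a live cluster.

Let $W_r$ be the set of pieces of rank greater than $r$ that have no live parent of rank greater than $r$. Each $W_r$ partitions the atoms, and $W_h$ consists of the atoms themselves. We call $W_0$ the \emph{top}, and we store its records together.

Let $P$ be the least power of two that is at least $5\ell\Lambda+5$. We fix $d$ so that $\ell^3\lambda^2P\le\lambda^d$ whenever $\lambda\ge\ell^{12}$. Thus
\begin{equation}\label{eq:B}
\ell^3\lambda^2P\le B.
\end{equation}
Each time the whole structure is built, we let $N$ be the least power of two that is at least $2P\lambda$ and at least twice the number of atoms. We let $h$ be the largest integer with $N/\lambda^h\ge2P$. The \emph{capacities} and \emph{periods} are
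\[\kappa_r=N/\lambda^{h-r}\quad(0\le r\le h),\qquad \pi_r=\kappa_{r-1}/(2P)\quad(1\le r\le h).\]
Then $1\le h\le\ell$, $h=O(\log_\lambda n)$ and $2P\le\kappa_0<2P\lambda$. The periods are integers with $\pi_{r+1}=\lambda\pi_r$. By \eqref{eq:B}, a page fits in $O(1)$ blocks, and so do $\kappa_0$ records.

\subsection{Invariants}

\begin{enumerate}
\item\label{i:tree} Every piece satisfies the definition of a cluster and has at most one live parent. The children of a live cluster are pieces.
\item\label{i:fresh} The records in the top are current. The page of a live cluster holds the records that its children had when it was created.
\item\label{i:guard} If a stub $x$ of a piece $C$ is not listed in $C$, then $C$ has a guard $g<x$ of the same class and the same current level.
\item\label{i:frozen} If a stub of a live cluster $C$ is unlisted in $C$ or is a guard of $C$, then its level has not changed since $C$ was created.
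\item\label{i:size} $|W_r|\le\kappa_r$ for $0\le r\le h$, except in the middle of a rebuild.
\end{enumerate}

A stub may thus have a copy in every layer. Only the highest copy needs to be current.

\subsection{Auxiliary operations}

The interface operations are assembled from the following:
\begin{itemize}
\item $\op{Raise}(u,i)$ promotes all tree edges of level $i$ in the component of $u$ in $F_i$. The marker of $u$ must be in the top.
\item $\op{Expose}(x)$ brings the atom $x$ into the top.
\item $\op{Pack}(r)$ builds layer $r$.
\item \op{Step} makes a small change and then rebuilds the layers that are due.
\end{itemize}

\subsubsection{Raising a component}\label{sec:raise}

For $a\in\partial C$, the \emph{local raise} $(a,i)$ on $C$ promotes the tree edges of level $i$ in the component of $a$ in $C\cap F_i$.

\begin{lemma}\label{lem:local}
Let $a'\in\partial C$. If $\beta_C(a,a')\ge i$, the local raise $(a,i)$ turns every value $\beta_C(a',\cdot)$ that equals $i$ into $i+1$ and preserves the others. If $\beta_C(a,a')<i$, it preserves all values $\beta_C(a',\cdot)$.
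\end{lemma}
\begin{proof}
Only a path whose least level is exactly $i$ can be affected. Such a path from $a'$ lies in the component of $a'$ in $C\cap F_i$. In the first case this is the component of $a$, so all level-$i$ edges of the path are promoted. In the second case it is another component, so none are.
\end{proof}

\paragraph{Algorithm.}
We define $\op{Raise}(u,i)$ on any family $\PP$ of disjoint clusters whose skeleton $H$ contains $u$. By default, $\PP$ is the top. For every $C\in\PP$ and $a\in\partial C$ with $\beta_H(u,a)\ge i$:
\begin{enumerate}
\item Update the types and the spine level in the record of $C$ according to Lemma~\ref{lem:local}.
\item If a value changed and $C$ is not an atom, append $(a,i)$ to its rear buffer.
\end{enumerate}

\paragraph{Correctness.}
By Lemma~\ref{lem:comp}, these local raises together promote exactly the required edges. A local raise $(a,i)$ promotes some edge if and only if $\beta_C(a,v)=i$ for some vertex $v$. Such a $v$ is in $\partial C$ or has its marker in $C$, so the record changes. Hence every local raise that has an effect is logged.

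For each $a$, the function $\beta_C(a,\cdot)$ starts with at most $\ell$ distinct values in $\{1,\dots,\ell\}$. Equal values stay equal, and every logged raise at $a$ increments one of them. So the rear buffer has at most $2\ell^2$ entries.

Now let $C$ be a live cluster at any depth. It does not contain the marker of $u$. Lemma~\ref{lem:comp}, applied to $C$ together with all atoms outside $C$, shows that \op{Raise} acts on $C$ by local raises. So the members of a class keep a common type. The same application of the lemma shows that this type determines which of them are connected to $u$ in $F_i$. We have proved:

\begin{lemma}\label{lem:class}
Let the marker of $u$ be in the top, and let $T$ be the component of $u$ in $F_i$. For every class of every piece, either all of its members touch $T$ or none does. \qed
\end{lemma}

\subsubsection{Exposing an atom}\label{sec:expose}

Each layer has a static dictionary that maps the name of every child stored in the layer to its page. We use two-level perfect hashing \cite{FKS84}, made deterministic by fixing one bit at a time, as in \cite{R96}. Here and below, sorting $x$ words costs $O(\ell(1+x/B))$ I/Os by binary merging.

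\begin{lemma}\label{lem:dict}
For $k$ keys of $O(\ell)$ bits, a dictionary of $O(k)$ words with $O(1)$ I/Os per lookup can be built deterministically in $O(1+\ell^3k/B)$ I/Os.
\end{lemma}
\begin{proof}
Given a division of the keys into buckets, we find a parity function $x\mapsto\sum_j\alpha_jx_j\bmod2$ that separates at least half of the pairs sharing a bucket. Fix $\alpha_1,\alpha_2,\dots$ in order. A pair whose highest differing bit is $j$ is separated by exactly one value of $\alpha_j$, whatever is chosen later. With the keys sorted by bucket and then by value, one scan counts these pairs and selects the better $\alpha_j$.

After refining by $\lceil\log_2k\rceil$ such functions, the bucket sizes $z$ satisfy $\sum z^2=O(k)$. Within a bucket, $\lceil2\log_2z\rceil$ further functions separate all keys and index a table of $O(z^2)$ slots. Buckets with $z^2\le B$ are handled in main memory during one scan. Every other bucket costs $O(\ell^3z^2/B)$ I/Os. A lookup reads two lists of $O(\ell)$ functions, a directory entry and a slot.
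\end{proof}

\paragraph{Algorithm.}
$\op{Expose}(x)$ does the following.
\begin{enumerate}
\item Set $C=x$. For $r=h,\dots,1$, look up $C$ in layer $r$. If this gives the page of a live cluster, replace $C$ by that cluster.
\item \emph{Open} the clusters found, in reverse order. To open a cluster $C$ of the top:
\begin{enumerate}
\item Read its page.
\item For each entry $(a,i)$ of its rear buffer, in order, run $\op{Raise}(a,i)$ on the family of its children.
\item Copy the levels of the stubs listed in $C$ into the records of the children.
\item Replace $C$ by its children in the top. Mark its page as dead, noting the number of the current step (Section~\ref{sec:step}).
\end{enumerate}
\end{enumerate}
$\op{Peek}(x)$ does the same on a scratch copy of the top and marks no page.

\paragraph{Correctness.}
Ranks decrease from child to parent, so the first step finds exactly the live clusters that contain $x$. The last of them is in the top. If no atom named $x$ exists, nothing is found and $x$ is absent from the top.

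Since $C$ was created, its tree edges have changed only by the logged raises. By Invariant~\ref{i:frozen}, only its listed stubs have changed level. Hence opening $C$ yields the current records of its children. Both \op{Expose} and \op{Peek} take $O(h)$ I/Os.

\subsubsection{Packing a layer}

We form groups by the rake and compress moves of tree contraction \cite{MR85}.

\begin{lemma}\label{lem:group}
A partition of the atoms into $k$ clusters can be coarsened into at most $\max\{20,k/(2\lambda)\}$ clusters, each a union of at most $\Lambda$ given ones, using $O(\ell^2)$ sorts of $O(k)$ words.
\end{lemma}
\begin{proof}
We describe a round that, for $k\ge20$, merges groups of at most three clusters and lowers their number by at least $k/40$. At most $\lceil40\ln(2\lambda)\rceil=O(\ell)$ rounds then suffice.

First shrink every boundary to the vertices that are shared with another cluster. Let $k_j$ be the number of clusters that now have $j$ boundary vertices.

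Suppose that $k_0+k_1\ge k/10$. Whenever two or more clusters have the same boundary of size at most one, merge them in pairs and at most one triple. If just one cluster has boundary $\{v\}$, merge it into a cluster with two boundary vertices that shares $v$. The latter receives at most two such clusters. The number of clusters drops by at least $(k_0+k_1-1)/2\ge k/40$.

Otherwise, consider the incidence graph between boundary vertices and clusters with nonempty boundary. It is a forest by Lemma~\ref{lem:comp}. It has $k_1+2k_2$ edges and $k_1+k_2$ cluster nodes, hence more than $k_2$ vertex nodes. Its leaves are the $k_1$ clusters with one boundary vertex, so at most $k_1$ nodes have degree three or more. Therefore more than $k_2-k_1>4k/5$ vertices are shared by exactly two clusters.

The union of such a pair is a cluster once the shared vertex is dropped from its boundary. Each cluster is in at most two pairs, so a maximal set of disjoint pairs has at least $k/4$ of them. We merge these. To find such a set, take the bit positions of the names in turn. The pairs whose names first differ at the current position form a bipartite graph of degree at most two. Two rounds of proposals from one side, among the unmatched clusters, leave none of these pairs available. This uses $O(\ell)$ sorts in all.
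\end{proof}

\paragraph{Algorithm.}
$\op{Pack}(r)$ is called when no cluster of rank at most $r$ is live. The top is then $W_r$, and it is kept on disk.
\begin{enumerate}
\item Group $W_r$ by Lemma~\ref{lem:group}. For each group, create a cluster $C$ of rank $r$ and write its page.
\item Using Lemma~\ref{lem:comp}, compute the spine level of $C$ and the type in $C$ of every class of every child. This gives the classes of $C$ and their marker counts. The rear buffer starts empty.
\item For each class of $C$ and each level $j$, the \emph{candidates} are the stubs of that class and level that are listed in a child. Put the $K$ smallest candidates into the front buffer, or all of them if there are fewer.
\item A chosen stub becomes a guard of $C$ if it is a guard of a child, or if it is the $K$-th stub of its front buffer.
\item Build the dictionary of layer $r$. The new clusters become the top.
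\end{enumerate}

\paragraph{Correctness.}
We must establish Invariant~\ref{i:guard} for $C$. Let $x$ be a stub of $C$ that is not listed in $C$. If $x$ was a candidate, the $K$-th stub of its front buffer is the required guard. Otherwise, the child that contains $x$ has a guard $g<x$ of the same class and level. Then $g$ and $x$ are also in the same class of $C$, and $g$ was a candidate. If $g$ was chosen, it is a guard of $C$. If not, the $K$-th stub of the front buffer is a smaller guard.

\subsubsection{Performing a step}\label{sec:step}

\paragraph{Algorithm.}
A clock $\tau$ counts the steps since layer $h$ was last built. A \op{Step} has three parts.
\begin{enumerate}
\item \op{Expose} at most five atoms.
\item In main memory, do any of the following:
\begin{itemize}
\item remove tree edges or stubs that are in the top;
\item add at most five atoms to the top, where every vertex they touch is new or has its marker in the top;
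\item call \op{Raise};
\item promote stubs that are listed, and are not guards, in a member of the top.
\end{itemize}
\item Increment $\tau$. If some period divides $\tau$, let $\pi_r$ be the largest one and \emph{rebuild}. For $j=1,\dots,r$, open all live clusters of rank $j$, by sorting their records by address and scanning layer $j$. Discard these layers and call $\op{Pack}(r),\dots,\op{Pack}(1)$. If $r=h$, choose $N$ and $h$ anew before packing all layers, and reset $\tau$ to $0$.
\end{enumerate}
The initial construction calls $\op{Pack}(h),\dots,\op{Pack}(1)$.

\paragraph{Correctness.}
If the marker of $v$ is in the top, every live cluster that touches $v$ has $v$ in its boundary. So new atoms respect Invariant~\ref{i:tree}.

A stub listed in a cluster is listed in the child that contains it, and it inherits that child's guard bit. Hence a promoted stub is listed, and is not a guard, in \emph{every} piece that contains it. This preserves Invariant~\ref{i:frozen}, and therefore Invariant~\ref{i:guard}.

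For Invariant~\ref{i:size}, the number of atoms is at most $N/2+5\pi_h\le\kappa_h$. Right after $\op{Pack}(r)$, we have $|W_{r-1}|\le\max\{20,\kappa_r/(2\lambda)\}=\kappa_{r-1}/2$. A step adds at most $5h\Lambda+5\le P$ members to $W_{r-1}$, and rebuilding layers $1,\dots,r-1$ adds none. Layer $r$ is rebuilt after $\pi_r$ steps, and $P\pi_r=\kappa_{r-1}/2$.

\subsection{Interface operations}

\subsubsection{Answering queries and inserting edges}

\paragraph{Algorithm.}
$\op{Connected}(u,v)$ peeks at both markers and tests whether $u$ and $v$ are connected in the skeleton of the scratch top. A vertex without a marker is isolated.

$\op{Insert}(uv)$ is one step. It exposes or creates both markers and makes the same test. It then adds a tree edge or two stubs, at level $1$.

\paragraph{Correctness.}
By Lemma~\ref{lem:comp}, two vertices of the skeleton of the top are connected in it exactly if they are connected in $F$.

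\subsubsection{Deleting edges}

\paragraph{Algorithm.}
The first step of $\op{Delete}(e)$ exposes and removes the atoms of $e$, if there are any. If $e=uv$ was a tree edge, set $i$ to its level and run \emph{search steps}. Each search step exposes the markers of $u$ and $v$, and also the stub at which the previous search step stalled, if any. It then does the following in main memory.
\begin{enumerate}
\item\label{d:side} Use Lemma~\ref{lem:comp} to find the classes of the top that touch the components of $u$ and of $v$ in $F_i$. Sum their marker counts and let $T$ be the smaller component, preferring that of $u$ in a tie. Call \op{Raise} on $T$ at level $i$.
\item\label{d:min} Let $X$ be the set of stubs of level $i$ that touch $T$ and are listed in the top. If $X$ is empty, decrement $i$; then stop if $i=0$, and otherwise go to~\ref{d:side}.
\item Let $x=\min X$. If $x$ is a guard, \emph{stall} at $x$: end this search step and start another.
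\item If the twin of $x$ is not in $X$, end the search. In one more step, expose both stubs of this edge and the markers of its endpoints. Replace the stubs by a tree edge of level $i$, and report it.
\item If the twin of $x$ is a guard, stall at the twin. Otherwise promote $x$ and its twin, and go to~\ref{d:min}.
\end{enumerate}

\paragraph{Correctness.}
Let $Y\supseteq X$ be the set of all stubs of level $i$ that touch $T$. By Invariant~\ref{i:guard} and Lemma~\ref{lem:class}, every stub of $Y\setminus X$ is larger than some guard in $X$. So $X$ is empty only if $Y$ is, and otherwise $x=\min Y$.

Suppose that $x$ is not a guard and that its twin is in $Y$. Twins are consecutive, so the twin is the second smallest stub of $Y$. No guard in $X$ precedes it, and hence it is in $X$. Thus the twin is in $X$ exactly if both endpoints of the edge are in $T$.

A search step that follows a stall finds the same $T$, and its repeated \op{Raise} has no effect. The algorithm therefore performs exactly the procedure of Lemma~\ref{lem:hlt}. It terminates because the number of stalls is bounded (Lemma~\ref{lem:stall}).

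\subsection{Analysis}

\begin{lemma}\label{lem:space}
The structure occupies $O(1+N/B)$ blocks.
\end{lemma}
\begin{proof}
Layer $h$ holds at most $N$ atoms of $O(1)$ words each. A layer $r<h$ takes $O(\lambda\kappa_r)=O(\kappa_{r+1})$ words, and the top takes $O(\kappa_1)$ words. These sizes form a geometric series, and we store the layers one after another. A rebuild needs working space of the same order.
\end{proof}

\subsubsection{Amortization}

\begin{lemma}\label{lem:step}
A step takes $O(\log_\lambda n)$ amortized I/Os. The initial construction takes $O(\log_\lambda n+s/\lambda)$ I/Os.
\end{lemma}
\begin{proof}
The exposures of a step cost $O(h)$ I/Os. Opening and repacking layer $r$ handles $O(\lambda\kappa_r)$ words. If these fit in main memory, this costs $O(1)$ I/Os. Otherwise it costs $O(\ell^3\lambda\kappa_r/B)$ I/Os, by Lemmata~\ref{lem:dict} and~\ref{lem:group}. It happens once in $\pi_r$ steps, and $\kappa_r/\pi_r=2P\lambda$. By \eqref{eq:B}, the cost per step and layer is
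\[O\left(1+\ell^3\lambda^2P/B\right)=O(1).\]
The value of $N$ grows by at most a constant factor when it is chosen anew, so this covers complete rebuilds too. The initial construction costs $O(h+\ell^3\lambda N/B)$, where $N=O(s+P\lambda)$.
\end{proof}

\begin{lemma}\label{lem:stall}
The $t$ updates cause at most $2\ell^2(s+t)/(K-2)$ stalls.
\end{lemma}
\begin{proof}
Consider a stall at a stub $g$ of level $i$. Following its guard bit downwards, we reach a live cluster $C$ in which $g$ is the $K$-th stub of a front buffer. By Invariant~\ref{i:frozen}, this is a buffer for level $i$.

The other $K-1$ stubs of the buffer are smaller than $g$. They still exist, since $C$ is live, and they touch $T$ by Lemma~\ref{lem:class}. But $g$ is the smallest or second smallest stub of level $i$ that touches $T$. So at least $K-2$ of them have been promoted since $C$ was created. We charge the stall to these promotions.

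The next step exposes $g$, so $C$ is dead before another stall occurs. Each cluster thus accounts for at most one stall. A promoted stub lies in at most $h\le\ell$ live clusters, so each promotion is charged at most $\ell$ times. At most $2(s+t)$ stubs are ever created, and each is promoted fewer than $\ell$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
An update uses at most three steps, plus one per stall. We have $K=\sqrt\lambda$, $\ell^3\le\lambda^{1/4}$ and $\log_\lambda n\le\ell$. By Lemmata~\ref{lem:step} and~\ref{lem:stall}, the stalls cost
\[O\left(\ell^3(s+t)/K\right)=O\left((s+t)/\lambda^{1/4}\right)\]
I/Os in total. The other steps cost $O(t\log_\lambda n)$, and Lemma~\ref{lem:step} bounds the construction. A query consists of two peeks. The space bound follows from Lemma~\ref{lem:space}, since $N=O(s'+B)$ at all times. The statement about the MSF follows from Lemma~\ref{lem:hlt}.
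\end{proof}

\section{Dynamic connectivity}

\begin{theorem}\label{thm:conn}
There is a constant $c$ such that, for $B\ge\log^c n$, a deterministic structure maintains an initially edgeless graph on $n$ vertices with $O(\log_B n)$ amortized I/Os per \op{Insert} and \op{Delete}, and $O(\log_B n)$ worst-case I/Os per \op{Connected}. It uses $O(1+(n+m)/B)$ blocks when the graph has $m$ edges.
\end{theorem}
\begin{proof}
Let $\lambda$ be the largest power of four that is at most $B^{1/d}$. For $c\ge13d$ we have $\lambda\ge\ell^{12}$ and $\log_\lambda n=O(\log_B n)$. Apply Theorem~\ref{thm:forest} with $s=0$ and all weights equal. Markers are created when they are first needed.
\end{proof}

\section{Applications to minimum spanning forests}

Theorem~\ref{thm:forest} maintains an MSF under deletions. To allow insertions, we adapt the reduction of \cite[Section 5]{HLT01}, which goes back to Henzinger and King \cite{HK97}. That reduction needs contracted copies of the forest, and our sets $W_r$ already provide them.

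\subsection{Data structure}

Take $\lambda$ as in Theorem~\ref{thm:conn}, and let $\mu$ be the largest power of four with $\mu^d\le\lambda^{1/4}$. If $c$ is large enough, then $\mu\ge\ell^{12}$ and $\log_\mu n=O(\log_B n)$.

We store $G$ and its MSF $F$ in a $\mu$-forest, the \emph{outer structure}. In this section, $h$, $P$, $\kappa_r$, $\pi_r$ and $W_r$ refer to it. We access it only through peeks and steps, and all its levels remain $1$. Each of its records also stores the heaviest edge on the spine, which is computed from the children when the cluster is created.

Whenever $\op{Pack}(r)$ is called, we form a graph $G_r$ from $W_r$. It has two kinds of edges:
\begin{itemize}
\item the edges of the skeleton of $W_r$, each with the name and weight of the heaviest edge on its spine;
\item the non-tree edges whose two stubs are both members of $W_r$.
\end{itemize}
The tree path between two skeleton vertices is a union of spines. Since $F$ is the MSF at the end of every step, the skeleton is the MSF of $G_r$. We build a $\lambda$-forest $D_r$ on $G_r$ with this spanning forest, and discard the previous $D_r$. Only deletions are applied to $D_r$.

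A non-tree edge of $G$ is \emph{covered} if both its stubs are in the top, or if it is a non-tree edge of some $D_r$. Between updates, every non-tree edge will be covered.

\subsection{Algorithms}

$\op{Insert}(e)$ is one step. Expose or create the markers of the endpoints. If the endpoints are not connected, add $e$ as a tree edge. Otherwise the skeleton of the top gives the heaviest edge $g$ on the tree path between them. If $e$ is heavier than $g$, add the stubs of $e$. If not, expose $g$ and the markers of its endpoints, replace $g$ by two stubs, and add $e$ as a tree edge.

$\op{Delete}(e)$ has four parts.
\begin{enumerate}
\item For every $r$, delete from $D_r$ the edge that represents $e$, if one is still present. This is either $e$ itself, or the skeleton edge whose spine contained $e$ when $D_r$ was built. Let $R$ be the set of the at most $h$ edges reported.
\item If $e\in F$, use peeks to find the lightest edge $f$ that reconnects $F-e$, among the edges of $R$ and those with both stubs in the top.
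\item In one step, remove $e$ and turn $f$, if it exists, into a tree edge.
\item For every other edge of $R$, expose both its stubs in a separate step.
\end{enumerate}

To find the skeleton edge in Part~1, run the lookups of $\op{Expose}(e)$ through layers $h,\dots,r+1$, counting a page as live if it was live when $D_r$ was built. The step numbers on dead pages decide this, and none of these layers has been rebuilt since. We obtain the chain of clusters from $e$ up to its member of $W_r$ at that time. The edge $e$ lay on the spine of that member exactly if, in every page of the chain, the child containing $e$ lies on the skeleton path between the two boundary vertices. The last page gives the name of the skeleton edge. This takes $O(h)$ I/Os for each $r$.

In Part~2, we test an edge of $R$ by peeking at its stubs and at $e$, and removing $e$ from the scratch skeleton. One peek at $e$ tests all edges that have both stubs in the top.

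\begin{theorem}\label{thm:msf}
There is a constant $c$ such that, for $B\ge\log^c n$, a deterministic structure maintains the MSF of an initially edgeless graph on $n$ vertices with $O(\log_B^2 n)$ amortized I/Os per \op{Insert} and \op{Delete}. It uses $O(1+(n+m)/B)$ blocks.
\end{theorem}
\begin{proof}
We first check that rebuilding layers $1,\dots,r$ keeps covered edges covered. The structures $D_j$ with $j>r$ are unaffected. An edge covered by the top has both stubs in $W_r$. If an edge is covered by $D_j$ with $j\le r$, then no live cluster of rank greater than $j$ contained its stubs when $D_j$ was built, and no cluster of such a rank has been created since. Again both stubs are in $W_r$. In either case the new $D_r$ covers the edge.

An edge that becomes a non-tree edge has both stubs in the top. A non-tree edge can lose its cover only by being reported in Part~1, and Part~4 restores the cover. So all non-tree edges are covered between updates.

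Insertions are correct by the cycle property. Let $e\in F$ be deleted, and suppose that $f^*$ is the lightest edge that reconnects $F-e$. If its stubs are not both in the top, then $f^*$ was a non-tree edge of some $D_r$. Suppose that it still is one after Part~1. Then it is the heaviest edge on a cycle of $D_r$. The spines of all skeleton edges remaining in $D_r$ are present in $G-e$. Expanding them shows that $f^*$ is the heaviest edge on a cycle of $G-e$. This is impossible, since $f^*$ is in the MSF of $G-e$. Hence $f^*\in R$, and Part~2 finds $f=f^*$.

An update makes $O(h)$ peeks, chain lookups and outer steps, and at most $h$ deletions in the structures $D_r$. Each costs $O(\log_B n)$ amortized I/Os, for a total of $O(\log_B^2 n)$.

It remains to pay for creating the structures $D_r$. The graph $G_r$ has size $O(\kappa_r)$ and is obtained by sorting $W_r$, within the cost of $\op{Pack}(r)$. Theorem~\ref{thm:forest} charges $O(\log_\lambda n+\kappa_r/\lambda^{1/4})$ further I/Os to each new $D_r$. This occurs once in $\pi_r$ outer steps, and
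\[\kappa_r/\pi_r=2P\mu\le\mu^d\le\lambda^{1/4},\qquad \sum_r1/\pi_r=O(1).\]
So these charges add $O(\log_B n)$ I/Os per outer step. Finally, the structures $D_r$ take $O(\sum_r\kappa_r)$ words together, which is of the same order as the outer structure.
\end{proof}

\end{document}
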